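\documentclass[12pt]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathbb B}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\title{Covering the sphere by sets of given diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kalai asked how many sets of a given diameter are needed to cover the sphere. For sets of spherical diameter $D$ in $S^n$, the known bounds are $1/\mu$ and $O(n\log n)/\mu$, where $\mu$ is the normalized measure of a cap of diameter $D$. We show that the answer is $n/\mu$ up to constant factors, in every dimension and uniformly for all $D$ bounded away from $\pi$. As a consequence, the constant of Kolmogorov and Tikhomirov for the $\varepsilon$-entropy of sets in $\R^n$ has order $n$. The lower bound rests on polarity and on a maximum principle for the heat equation.
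\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

For $0<D<\pi$, let $N_n(D)$ be the least number of sets of spherical diameter at most $D$ that cover the unit sphere $S^n\subset\R^{n+1}$. Equivalently, $N_n(D)$ is the chromatic number of the Borsuk graph, in which two points of $S^n$ are adjacent if their distance exceeds $D$ (see \cite{AEMM}). In his survey on Borsuk's problem, Kalai \cite[Section 4.4]{Kal15} asks for the value of $N_n(D)$. These numbers also enter Tolmachev's recent upper bounds on Borsuk numbers \cite{Tol26}.

Let $\mu(r)$ denote the normalized measure of a cap of radius $r$ in $S^n$. By the isodiametric inequality of Schmidt \cite{Sch48}, a set of diameter $D$ has measure at most $\mu(D/2)$. Hence,
\begin{equation}
\label{eq:trivial}
N_n(D)\geq \frac{1}{\mu(D/2)}.
\end{equation}
The best upper bounds that we know of come from coverings by caps. They go back to Rogers \cite{Rog57,Rog63}, and the following version holds for all radii (see also Dumer \cite{Dum07}).

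\begin{theorem}[B\"or\"oczky--Wintsche \cite{BW03}]
\label{thm:BW}
There is an absolute constant $C$ such that for $n\geq 3$ and $0<r<\frac\pi2$ the sphere $S^n$ can be covered by at most $Cn\log n/\mu(r)$ caps of radius $r$.
\end{theorem}

This leaves a gap of order $n\log n$. Our main result closes it, and shows that neither of the two bounds has the right order.

\begin{theorem}
\label{thm:main}
For every $D_0\in(0,\pi)$ there are constants $c,C>0$ such that for all $n\geq1$ and all $0<D\leq D_0$ we have
\[
\frac{c\,n}{\mu(D/2)}\leq N_n(D)\leq\frac{C\,n}{\mu(D/2)}.
\]
\end{theorem}

The theorem does not treat diameters that tend to $\pi$ as $n$ grows. The sets that we use for the upper bound are not all caps, so we make no claim about the logarithm in Theorem \ref{thm:BW}.

The Euclidean version of the problem is older. Kolmogorov and Tikhomirov \cite{KT59} defined the $\varepsilon$-entropy of a set $\Omega$ as the logarithm of the least number $\mathcal N_\varepsilon(\Omega)$ of sets of diameter at most $2\varepsilon$ that cover $\Omega$. They showed that for bounded Jordan measurable sets $\Omega\subset\R^n$ of positive volume the limit
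\begin{equation}
\label{eq:KT}
\theta_n=\lim_{\varepsilon\to0}\frac{\mathcal N_\varepsilon(\Omega)\,\kappa_n\varepsilon^n}{\vol(\Omega)}
\end{equation}
exists and does not depend on $\Omega$. Here we normalize by the volume $\kappa_n$ of the unit ball. The isodiametric inequality and Rogers' theorem \cite{Rog57} give $1\leq\theta_n=O(n\log n)$.

\begin{theorem}
\label{thm:euclid}
There are absolute constants $c,C>0$ such that $cn\leq\theta_n\leq Cn$ for all $n\geq1$.
\end{theorem}

For coverings of $\R^n$ by equal \emph{balls}, a linear lower bound is the classical theorem of Coxeter, Few and Rogers \cite{CFR59}. Its proof uses the Delaunay triangulation of the centers. A general set of diameter $2$ can have sharp edges and circumradius close to $\sqrt2$, and this is the main difficulty in the lower bound.

We overcome it with polarity, a tool suggested by the solution of the spherical isominwidth problem by Freyer and Sagmeister \cite{FS24}. They use that polarity exchanges width at least $\frac\pi2$ with diameter at most $\frac\pi2$. They replace the given body by a better one within this class, and then bound its area through a relation between the body and its polar. In our setting, a set of diameter $2$ in $\R^n$ lifts to a spherical set of diameter at most $\frac\pi2$, wherever the origin is placed. Within this class there is enough room to round off all of its edges, and the Blaschke--Santal\'o inequality bounds the volume of the rounded body.

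Section \ref{sec:prelim} collects what we need on caps and on polarity. In Section \ref{sec:lower} we carry out the rounding and prove the lower bound of Theorem \ref{thm:main}. In Section \ref{sec:upper} we construct the covering for the upper bound, and we deduce Theorem \ref{thm:euclid}.

\section{Caps and polarity}
\label{sec:prelim}

We write $d(x,y)$ for the spherical distance, $\sigma$ for the uniform probability measure on $S^n$, and $\area$ for the unnormalized surface measure. Closed spherical caps are denoted by $B(x,r)$ and closed Euclidean balls by $\B(x,r)$. For a compact set $X\subseteq S^n$ we put $X_r=\bigcup_{x\in X}B(x,r)$. In particular, $\mu(r)=1$ for $r\geq\pi$.

Throughout, $D_0$ is fixed, $0<D\leq D_0$, and
\[
R=\tfrac D2,\qquad s=\sin R,\qquad s_0=\sin\tfrac{D_0}2,\qquad R_1=\tfrac{D_0+\pi}{4}<\tfrac\pi2.
\]
The letters $c$ and $C$ stand for positive constants that depend only on $D_0$ and may change from line to line. Numbered constants keep their value. When we say that $n$ is large, the threshold depends only on $D_0$.

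\subsection{Caps and parallel sets}

The following facts are standard. The first is a spherical version of an inequality of Kneser \cite{Kne51}.

\begin{lemma}
\label{lemma:caps}
Let $X\subseteq S^n$ be compact and non-empty.
\begin{enumerate}
\item For $r>0$ and $a\geq1$ we have $\sigma(X_{ar})\leq a^n\sigma(X_r)$. In particular, $\mu(ar)\leq a^n\mu(r)$.
\item For $0<r\leq r'\leq\frac\pi2$ we have $\mu(r)\leq(\sin r/\sin r')^n\mu(r')$. In particular, $\mu(r)\leq\sin^nr$, and $\mu(r)\leq(r/r')^{cn}\mu(r')$ if $r'\leq R_1$.
\item If $0\leq t<r<\pi$ and $\sigma(X_t)\leq\mu(r)$, then $\sigma(X)\leq\mu(r-t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I(r)=\int_0^r\sin^{n-1}t\,dt$. Since $\sin t/t$ decreases, $I(r)/r^n$ is non-increasing on $(0,\pi]$. If $X$ is finite, the Voronoi cell of $x\in X$ is star-shaped about $x$, with radial function $\ell$, say. The measure of its intersection with $X_r$ is proportional to $\int I(\min\{r,\ell(u)\})\,du$, where $u$ ranges over the unit tangent vectors at $x$. This proves (1) for finite sets. In general, we take a finite $\delta$-dense subset $X'$ of $X$, use $X_{ar}\subseteq X'_{ar+\delta}$, and let $\delta\to0$.

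For (2), note that $I(r)/\sin^nr=\int_0^1u^{n-1}(1-u^2\sin^2r)^{-1/2}du$ is non-decreasing on $(0,\frac\pi2]$. The last assertion follows since $r\cot r\geq R_1\cot R_1>0$ on $(0,R_1]$. Statement (3) is the spherical isoperimetric inequality \cite{Sch48}.
\end{proof}

A set of diameter at most $D$ lies in a cap of radius $2R$. On the other hand, the caps of radius $R$ about a maximal $R$-separated set cover $S^n$, and there are at most $1/\mu(R/2)$ of them. Thus, by Lemma \ref{lemma:caps}(1),
\[
2^{-n}\leq N_n(D)\,\mu(R)\leq2^n.
\]
So it suffices to prove Theorem \ref{thm:main} for large $n$.

\subsection{Polarity}

For a convex body $K\subset\R^m$ with the origin in its interior, let
\[
K^\star=\{y\in\R^m\colon\langle x,y\rangle\leq1\text{ for all }x\in K\}.
\]
The Blaschke--Santal\'o inequality \cite[Section 10.5]{Sch14} states that
\begin{equation}
\label{eq:santalo}
\vol(K)\vol(K^\star)\leq\kappa_m^2\quad\text{if the centroid of $K$ is the origin.}
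\end{equation}

Let $\widehat K\subset S^m$ be the radial projection of $K\times\{1\}$. Then $\diam\widehat K\leq\frac\pi2$ if and only if
\begin{equation}
\label{eq:selfpolar}
\langle x,y\rangle\geq-1\quad\text{for all }x,y\in K,
\end{equation}
that is, if $-K\subseteq K^\star$. By \cite[Lemma 2.2]{FS24}, this says that the spherical polar of $\widehat K$ has width at least $\frac\pi2$. Enlarging $K$ subject to \eqref{eq:selfpolar} is therefore dual to the passage to a reduced body in \cite{FS24}. We enlarge $K$ by balls.

\begin{prop}
\label{prop:round}
Let $K\subset\R^m$ be a compact set of diameter at most $2$. There is a compact set $E\subset\R^m$ with $\vol(E)\leq2\kappa_m$ such that every point of $K$ lies in a ball of radius $\frac13$ contained in $E$.
\end{prop}

\begin{proof}
We may assume that $K$ has at least two points. For $o\in\R^m$, consider the convex body
\[
K(o)=\conv\bigcup_{z\in K}\B\left(\frac{o+2z}3,\frac{|z-o|}3\right).
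\]
It depends continuously on $o$, and so does its centroid. If $K\subseteq\B(0,r)$ and $|o|\leq3r$, then $K(o)\subseteq\B(0,3r)$. By Brouwer's fixed point theorem, there is a point $o$ which is the centroid of $K(o)$. (A similar centering is used by Fradelizi and Meyer \cite{FM07}.) After a translation, $o=0$.

We claim that $K(0)$ satisfies \eqref{eq:selfpolar}. By bilinearity, it is enough to consider $x=\frac13(2z+u)$ and $y=\frac13(2z'+u')$, where $z,z'\in K$, $|u|\leq|z|$ and $|u'|\leq|z'|$. Put
\[
a=\frac{z-z'}2,\qquad b=\frac{z+z'}2,\qquad p=\frac{u-u'}2,\qquad q=\frac{u+u'}2.
\]
Then $|a|\leq1$ and $|p|^2+|q|^2\leq|a|^2+|b|^2$. Hence,
\[
\begin{split}
-9\langle x,y\rangle&=|2a+p|^2-|2b+q|^2\\
&=6|a|^2+3\big(|p|^2+|q|^2-|b|^2\big)-2|a-p|^2-|b+2q|^2\leq9|a|^2\leq9.
\end{split}
\]
So $-K(0)\subseteq K(0)^\star$, and \eqref{eq:santalo} gives $\vol(K(0))\leq\kappa_m$.

Let $E=K(0)\cup\B(0,1)$. A point $z\in K$ lies in $\B(0,1)$ if $|z|\leq1$. Otherwise it lies in the ball $\B(2z/3,|z|/3)\subseteq K(0)$, whose radius exceeds $\frac13$. In both cases we can shrink the ball to radius $\frac13$ so that it still contains $z$.
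\end{proof}

Polarity also shows that only a small volume can stick out of a ball about the centroid.

\begin{lemma}
\label{lemma:outside}
Let $K\subset\R^m$ be a convex body of diameter at most $2$ with centroid at the origin, and let $0<\delta<1$. Then $K'=\{y\in K\colon|y|\geq1+\delta\}$ has volume at most $(1-\delta^2)^{m/2}\kappa_m$.
\end{lemma}

\begin{proof}
For $x\in K$ and $y\in K'$ we have $\langle y-x,y\rangle\leq2|y|$, and so $-\langle x,y\rangle\leq2|y|-|y|^2\leq1-\delta^2$. Thus $K'$ is contained both in $K$ and in $-(1-\delta^2)K^\star$. By \eqref{eq:santalo}, $\vol(K')^2\leq(1-\delta^2)^m\kappa_m^2$.
\end{proof}

\section{Kalai's problem: the lower bound}
\label{sec:lower}

\subsection{Rounding a spherical set of given diameter}

We first transfer Proposition \ref{prop:round} to the sphere.

\begin{prop}
\label{prop:sphereround}
There is $\varepsilon_0\in(0,\frac12]$ depending only on $D_0$ with the following property. If $\rho=\varepsilon_0R$ and $A\subset S^n$ is a non-empty closed set of diameter at most $D$, then there is a compact set $X\subseteq S^n$ with
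\[
A\subseteq X_\rho\qquad\text{and}\qquad\sigma(X_\rho)\leq C\mu(R).
\]
\end{prop}

\begin{proof}
We construct a compact set $W\subseteq S^n$ with $\area(W)\leq Cs^n\kappa_n$ such that every point of $A$ lies in a cap of radius at least $cR$ contained in $W$. This suffices. Indeed, a cap of radius $R$ projects onto an $n$-ball of radius $s$, so its area is at least $s^n\kappa_n$. For $\varepsilon_0\leq c$ we can then take $X=\{x\colon B(x,\rho)\subseteq W\}$.

Fix $\delta\in(0,1)$ depending only on $D_0$ such that $s_1=(1+2\delta)s_0<1$, and put $t=\delta^2s/4$. The convex body $K=\conv A+\B(0,t)\subset\R^{n+1}$ has diameter at most $2(s+t)$. Let $o$ be its centroid, and write $A=A'\cup A''$, where
\[
A'=\{z\in A\colon|z-o|\leq(1+2\delta)s\},\qquad A''=\{z\in A\colon|z-o|\geq(1+2\delta)s\}.
\]
We treat the two parts separately and let $W=W'\cup W''$.

\medskip
\noindent\textbf{Step 1: the set \boldmath$A''$.} Let $W''=(A'')_{t/2}$, and note that $t/2\geq cR$. If $x\in W''$ and $1\leq a\leq1+t/2$, then $ax$ is within Euclidean distance $t$ of $A''$. Hence $ax\in K$, and
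\[
|ax-o|\geq(1+2\delta)s-t\geq(1+\delta)(s+t).
\]
By Lemma \ref{lemma:outside}, and since $(1-\delta^2)(1+\delta^2/4)^2\leq1$,
\[
\frac t2\area(W'')\leq(1-\delta^2)^{(n+1)/2}(s+t)^{n+1}\kappa_{n+1}\leq s^{n+1}\kappa_{n+1}\leq2s^{n+1}\kappa_n.
\]
Thus $\area(W'')\leq16\delta^{-2}s^n\kappa_n$.

\medskip
\noindent\textbf{Step 2: the set \boldmath$A'$.} We may assume that $A'\neq\emptyset$, and then $o\neq0$. Let $P$ be the orthogonal projection onto $o^\perp$. For $z\in A'$ we have
\[
2\langle z,o\rangle\geq1-s_1^2+|o|^2\geq2|o|\sqrt{1-s_1^2},
\]
so $|Pz|\leq s_1$. The set $PA'$ has diameter at most $2s$. By Proposition \ref{prop:round}, there is a compact set $E\subset o^\perp$ of volume at most $2s^n\kappa_n$ such that every point of $PA'$ lies in an $n$-ball of radius $s/3$ contained in $E$. With $s_2=(1+s_1)/2$, let
\[
W'=\{x\in S^n\colon Px\in E,\ |Px|\leq s_2\}.
\]
This set consists of two graphs over a subset of $E$, so $\area(W')\leq4(1-s_2^2)^{-1/2}s^n\kappa_n$.

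Let $z\in A'$ and $r=s(1-s_1)/6$. Since $2r\leq s/3$, there is a unit vector $\nu\in o^\perp$ such that the $n$-ball of radius $r$ about $Pz-r\nu$ is contained in $E$. Since also $s_1+2r\leq s_2$, the set
\[
S^n\cap\B(z-r\nu,r)=\{x\in S^n\colon\langle x,z-r\nu\rangle\geq\langle z,z-r\nu\rangle\}
\]
is contained in $W'$. It is a cap containing $z$, and its radius is the angle between $z$ and $z-r\nu$. The sine of this angle is
\[
\frac{r\sqrt{1-\langle z,\nu\rangle^2}}{|z-r\nu|}\geq\frac r2\sqrt{1-s_1^2}\geq cR.\qedhere
\]
\end{proof}

Next, we replace the rounded set by a function. For $\Lambda>0$, we call a continuous function $f\colon S^n\to[0,\infty)$ \emph{$\Lambda$-convex} if
\[
(f\circ\gamma)''\geq-\Lambda\,f\circ\gamma
\]
holds in the sense of distributions for every unit speed great circle $\gamma$. For smooth $f$, this means that all eigenvalues of $\Hess f$ are at least $-\Lambda f$. Norms of functions are taken with respect to $\sigma$.

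\begin{lemma}
\label{lemma:weight}
Let $n$ be large and $\Lambda=6n/\rho^2$. For every non-empty closed set $A\subset S^n$ of diameter at most $D$ there is a $\Lambda$-convex function $f$ with $f\geq1$ on $A$ and $\|f\|_1+\|f\|_2^2\leq C\mu(R)$.
\end{lemma}

\begin{proof}
Let $X$ be given by Proposition \ref{prop:sphereround}. Let $\varphi(u)=e^u$ for $u\leq0$ and $\varphi(u)=1+u$ for $u\geq0$. Then $\varphi$ is convex, $\varphi'$ is Lipschitz, and $0<\varphi'\leq\varphi$. Put
\[
f_p(x)=\varphi\big(\Lambda(\langle x,p\rangle-\cos\rho)\big),\qquad f(x)=\max_{p\in X}f_p(x)=\varphi\big(\Lambda(\cos d(x,X)-\cos\rho)\big).
\]
Clearly $f\geq1$ on $X_\rho\supseteq A$. Along a great circle $\gamma$ we have $\langle\gamma,p\rangle''\geq-1$, and so
\[
(f_p\circ\gamma)''\geq-\Lambda f_p\circ\gamma\geq-\Lambda f\circ\gamma\qquad(p\in X).
\]
If $F''=f\circ\gamma$, then all the functions $f_p\circ\gamma+\Lambda F$ are convex, and so is their maximum. Hence $f$ is $\Lambda$-convex.

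It remains to estimate the norms. We write $t=d(x,X)$. For $\rho\leq t\leq\pi$, using $\rho\leq1$,
\[
\cos\rho-\cos t=2\sin\frac{t+\rho}2\sin\frac{t-\rho}2\geq\frac{4\rho(t-\rho)}{\pi^2}\geq\frac{\rho(t-\rho)}3.
\]
So for an integer $j\geq0$ we have $f\leq e^{-2j}$ on the shell $j\leq n(t-\rho)/\rho\leq j+1$. By Lemma \ref{lemma:caps}(1), this shell has measure at most $e^{j+1}\sigma(X_\rho)$. These shells contribute at most $C\mu(R)$ to $\int(f+f^2)\,d\sigma$.

For $t\leq\rho$ we have $\cos t-\cos\rho\leq\rho(\rho-t)$. So for $0\leq j<n$ we have $f\leq6j+7$ on the shell $j\leq n(\rho-t)/\rho\leq j+1$. By Lemma \ref{lemma:caps}(2), and since $n$ is large, there is $R'=R(1+C/n)\leq\min\{2R,R_1\}$ with $\sigma(X_\rho)\leq\mu(R')$. By the three parts of Lemma \ref{lemma:caps}, the measure of the shell is at most
\[
\sigma(X_{\rho-j\rho/n})\leq\mu\left(R'-\frac{j\rho}n\right)\leq\left(1-\frac{\varepsilon_0j}{2n}\right)^{cn}\mu(R')\leq Ce^{-cj}\mu(R).
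\]
Summing over $j$ finishes the proof.
\end{proof}

\subsection{Coverings by \boldmath$\Lambda$-convex functions}

Let $H_\tau=e^{\tau\Delta}$ be the heat semigroup of $S^n$. The spherical Laplacian is induced by the Casimir operator of $SO(n+1)$. Therefore $H_\tau f(x)=\int f(gx)\,d\nu_\tau(g)$, where $\nu_\tau$ is the heat kernel probability measure on $SO(n+1)$. As an average of rotations, $H_\tau$ preserves $\Lambda$-convexity.

\begin{prop}
\label{prop:heat}
Let $f_1,\dots,f_N$ be $\Lambda$-convex functions with $\max_if_i\geq1$ on $S^n$. Let $\lambda>\Lambda$, put $b(\tau)=(1+\lambda\tau)^2$, and define $T>0$ by $b(T)=\lambda/\Lambda$. Then
\[
\sum_{i=1}^N\left(\|f_i\|_2^2+\int_0^Tb'(t)\,\|H_tf_i\|_2^2\,dt\right)\geq\frac{\lambda}{8e^2\Lambda}.
\]
\end{prop}

The proof borrows an idea from discrepancy theory: one moves only in directions orthogonal to the few constraints that are about to be violated. See Beck and Fiala \cite{BF81} and, for a random walk version, Lovett and Meka \cite{LM15}. We use it in the form of a maximum principle.

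\begin{proof}
Replacing $f_i$ by $(1+\delta)H_\tau f_i$ with $\tau$ small, and letting $\delta,\tau\to0$, we may assume that the $f_i$ are smooth. Define
\[
v_i(\tau)=H_\tau f_i,\qquad q_i(\tau)=H_\tau(f_i^2)+\int_0^\tau b'(t)\,H_{\tau-t}\big(v_i(t)^2\big)\,dt.
\]
Jensen's inequality gives $H_{\tau-t}(v_i(t)^2)\geq v_i(\tau)^2$. Hence,
\begin{equation}
\label{eq:q}
q_i\geq b\,v_i^2\qquad\text{and}\qquad\partial_\tau q_i=\Delta q_i+b'v_i^2\geq\Delta q_i.
\end{equation}
The function $v_i(\tau)$ is $\Lambda$-convex. Since $\Hess(v_i^2)\geq2v_i\Hess v_i$, its square is $2\Lambda$-convex, and so is $q_i(\tau)$.

Let $a(\tau)=\lambda\tau/(1+\lambda\tau)$, so that $0\leq a\leq1$ and $a'=\lambda/b$. Put $u_i=e^av_i$ and $p_i=e^{2a}q_i$. By \eqref{eq:q}, $p_i\geq bu_i^2$. Let $G$ be a smooth non-decreasing function with $G=0$ on $(-\infty,\frac12]$ and $G=1$ on $[1,\infty)$. With $M=\lambda/(4\Lambda)$, we consider
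\[
Z=\sum_{i=1}^N\big(p_i+M\,G(u_i)\big).
\]
We claim that
\begin{equation}
\label{eq:Z}
Z\geq M\quad\text{on }[0,T]\times S^n.
\end{equation}
For $\tau=0$ this holds because $\max_if_i\geq1$. Suppose that \eqref{eq:Z} fails. Then for small $\varepsilon>0$ the minimum of $Z+\varepsilon\tau$ is less than $M$, and it is attained at a point $(\tau,x)$ with $\tau>0$. At this point,
\[
Z<M,\qquad\partial_\tau Z\leq-\varepsilon,\qquad\Hess Z\geq0.
\]
Let $I=\{i\colon u_i(\tau,x)>\frac12\}$. Since $|I|\,b/4\leq\sum_ip_i<M$, we have
\begin{equation}
\label{eq:few}
\Lambda|I|\leq\frac{4M\Lambda}{b}=a'.
\end{equation}
Let $V\subseteq T_xS^n$ be the orthogonal complement of the gradients $\nabla u_i$, $i\in I$, and let $\Delta_V$ denote the trace of the Hessian on $V$. The codimension of $V$ is at most $|I|$. Using the convexity properties together with \eqref{eq:q} and \eqref{eq:few}, we obtain for all $1\leq i\leq N$
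\[
\begin{split}
\partial_\tau u_i&=\Delta u_i+a'u_i\geq\Delta_Vu_i+(a'-\Lambda|I|)u_i\geq\Delta_Vu_i,\\
\partial_\tau p_i&\geq\Delta p_i+2a'p_i\geq\Delta_Vp_i+2(a'-\Lambda|I|)p_i\geq\Delta_Vp_i.
\end{split}
\]
Moreover, $\Delta_V(G(u_i))=G'(u_i)\Delta_Vu_i$ for every $i$, because $\nabla u_i\perp V$ if $i\in I$, and $G''(u_i)=0$ if $i\notin I$. As $G'\geq0$, it follows that $\partial_\tau Z\geq\Delta_VZ\geq0$. This contradiction proves \eqref{eq:Z}.

At time $T$ we have $M\,G(u_i)\leq4Mu_i^2=b(T)u_i^2\leq p_i$. Integrating \eqref{eq:Z} over the sphere therefore yields
\[
M\leq2e^2\sum_{i=1}^N\int q_i(T)\,d\sigma.
\]
Since the heat semigroup preserves integrals, this is the assertion.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Let $n$ be large, and let $S^n$ be covered by $N$ sets of diameter at most $D$. We may assume that they are closed and non-empty. Let $f_1,\dots,f_N$ be the functions from Lemma \ref{lemma:weight}. To estimate $\|H_tf_i\|_2$, we separate low and high frequencies, as in Nash \cite{Nash58}.

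Let $k=\lfloor c_1n/s\rfloor$, where $c_1>0$ is chosen below, and let $d_k$ be the dimension of the space of spherical harmonics of degree at most $k$. The dimensions of the individual eigenspaces have the generating function $(1+x)(1-x)^{-n}$. Hence $d_k\leq2x^{-k}(1-x)^{-n}$ for $0<x<1$. We take $x=1-\alpha s$ with $\alpha=2/(1+s_0)>1$. Since $\alpha s\leq\alpha s_0<1$, we have $\log(1/x)\leq Cs$, and we can fix $c_1$ so that $x^{-k}\leq\alpha^{n/2}$. Together with $\mu(R)\leq s^n$ this gives
\[
d_k\,\mu(R)\leq2\alpha^{-n/2}.
\]
The kernel of the orthogonal projection onto the harmonics of degree at most $k$ is bounded in absolute value by its diagonal value $d_k$. So the projection of $f_i$ has squared norm at most $d_k\|f_i\|_1^2\leq C\alpha^{-n/2}\mu(R)$. On harmonics of degree $j>k$, the eigenvalue $j(j+n-1)$ of $-\Delta$ is at least $\lambda=(c_1n/s)^2$. Thus,
\[
\|H_tf_i\|_2^2\leq C\big(\alpha^{-n/2}+e^{-2\lambda t}\big)\mu(R).
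\]
Since $1\leq R/s\leq\frac\pi2$, the ratio $\lambda/\Lambda=c_1^2\varepsilon_0^2R^2n/(6s^2)$ lies between $cn$ and $Cn$. In particular, $\lambda>\Lambda$. We have $\int_0^Tb'(t)\,dt\leq Cn$ and $\int_0^\infty b'(t)e^{-2\lambda t}\,dt=\frac32$. Proposition \ref{prop:heat} now gives
\[
cn\leq CN\big(1+n\alpha^{-n/2}\big)\mu(R)\leq CN\mu(R).\qedhere
\]
\end{proof}

\section{Kalai's problem: the upper bound}
\label{sec:upper}

\subsection{Construction of the covering}

We begin with $Cn/\mu(R)$ random caps of radius $R$, as in Rogers' method. They leave a sparse set of holes, which we then cover with parts of slightly larger caps. A larger cap has too large a diameter, but only because of pairs of points that are almost opposite with respect to its center. Few holes have another hole opposite to them, so the cap can take most of the holes that it contains.

Throughout this subsection $n$ is large, and
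\[
\eta=\frac R{\sqrt n},\qquad r_j=R\left(1+\frac jn\right)\quad\text{for integers }-1\leq j\leq\log n.
\]
Thus $R/2\leq r_j\leq\min\{2R,R_1\}$. For $p\in S^n$, let $J_p(x)=2\langle x,p\rangle p-x$ be the reflection of the sphere in the point $p$.

As in Dumer \cite{Dum07}, we discretize at the scale $n^{-1/2}$. A cap of radius $\eta$ is covered jointly by several large caps. For this we use Wendel's theorem \cite{Wen62}: if $m\geq1$ independent points in $\R^n$ have a common absolutely continuous distribution that is symmetric about the origin, then their convex hull misses the origin with probability $2^{1-m}\sum_{k=0}^{n-1}\binom{m-1}k$.

\begin{lemma}
\label{lemma:wendel}
Let $z\in S^n$ and $0\leq j\leq\log n$, and let $\Omega\subseteq B(z,r_{j-1})$ be a $J_z$-invariant Borel set. Choose $L$ points of $S^n$ independently and uniformly. With probability at least $1-3^ne^{-L\sigma(\Omega)/3}$, the caps of radius $r_j$ about the chosen points in $\Omega$ cover $B(z,\eta)$.
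\end{lemma}

\begin{proof}
Suppose that exactly $m$ of the points fall into $\Omega$, and project them orthogonally to $z^\perp$. Since $\sum_{k<n}\binom{m-1}k\leq3^{n-1}(4/3)^{m-1}$, Wendel's theorem shows that the convex hull of the projections misses the origin with probability at most $3^n(2/3)^m$. This bound is trivially true for $m=0$. Its average over $m$ is $3^n(1-\sigma(\Omega)/3)^L\leq3^ne^{-L\sigma(\Omega)/3}$.

Now suppose that the convex hull contains the origin, and let $y\in B(z,\eta)$. There is a chosen point $p\in\Omega$ such that the projections of $p$ and $y$ have non-negative inner product. With $r=r_{j-1}$, we get $\langle y,p\rangle\geq\cos\eta\cos r$. So $d(y,p)\leq r'$, where $r'\in[r,\frac\pi2]$ is defined by $\cos r'=\cos\eta\cos r$. Finally,
\[
(r'-r)\sin r\leq\cos r-\cos r'\leq\tfrac12\eta^2\cos r,
\]
and hence $r'-r\leq\eta^2/(2r)\leq R/n$.
\end{proof}

The next lemma is one round of the construction. The set $Y$ consists of the centers of the small caps that are not yet covered.

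\begin{lemma}
\label{lemma:step}
There is an integer $j_0\geq1$ depending only on $D_0$ such that the following holds for $j_0\leq j\leq\log n$. Let $Y\subset S^n$ be finite with
\begin{equation}
\label{eq:size}
|Y|\leq\frac{(e^{-j}\sqrt n)^n}{\mu(R)}.
\end{equation}
Then there is $Y'\subseteq Y$ with $|Y'|\leq e^{-n}|Y|$ such that $(Y\setminus Y')_\eta$ can be covered by at most $Cne^{-cj}/\mu(R)$ sets of diameter at most $D$.
\end{lemma}

\begin{proof}
Put $h=8\sqrt j\,\eta$. Since $n$ is large, $h\leq R$. We call $p\in S^n$ \emph{free} for $z\in Y$ if
\[
d(p,z)\leq r_{j-1}\qquad\text{and}\qquad d(J_pz,Y)>h.
\]
For $p\in S^n$, we define
\[
A_p=B(p,r_j)\cap\bigcup\{B(z,\eta)\colon z\in Y,\ p\text{ is free for }z\}.
\]

\noindent\textbf{Step 1: \boldmath$\diam A_p\leq D$.} Let $y,y'\in A_p$, say $y\in B(z,\eta)$ and $y'\in B(z',\eta)$, where $p$ is free for $z$ and $z'$. Suppose that $d(y,y')>2R$. Then
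\[
\langle y',J_py\rangle=2\langle y,p\rangle\langle y',p\rangle-\langle y,y'\rangle\geq2\cos^2r_j-\cos2R=1-2(\sin^2r_j-\sin^2R).
\]
Since $\sin^2r_j-\sin^2R\leq r_j^2-R^2\leq3j\eta^2$, we obtain $|y'-J_py|^2\leq12j\eta^2$, and thus $d(y',J_py)\leq6\sqrt j\,\eta$. As $J_p$ is an isometry, $d(z',J_pz)\leq6\sqrt j\,\eta+2\eta\leq h$. This is impossible, because $p$ is free for $z$.

\medskip
\noindent\textbf{Step 2: the measure of the free centers.} Fix $z\in Y$ and let $m(z)=|Y\cap B(z,5R)|$. In polar coordinates about $z$, the map $p\mapsto J_pz$ is $(t,u)\mapsto(2t,u)$. On $B(z,r_{j-1})$ it is injective, and its Jacobian is $2(2\cos t)^{n-1}\geq\cos^nR_1$. If $p\in B(z,r_{j-1})$ is not free for $z$, then $J_pz$ is within distance $h$ of a point of $Y$, and this point lies in $B(z,5R)$. By Lemma \ref{lemma:caps}(2), $\mu(h)\leq(4\pi\sqrt{j/n})^n\mu(R)$. So with $C_1=4\pi/\cos R_1$, the points of $B(z,r_{j-1})$ that are not free for $z$ have measure at most
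\[
m(z)\big(C_1\sqrt{j/n}\big)^n\mu(R).
\]
We call $z$ \emph{crowded} if $m(z)>m_j=\frac14(C_1\sqrt{j/n})^{-n}$. Let $\Omega_z$ be the set of all $p$ such that both $p$ and $J_zp$ are free for $z$. It is $J_z$-invariant. If $z$ is not crowded, then
\begin{equation}
\label{eq:free}
\sigma(\Omega_z)\geq\mu(r_{j-1})-\tfrac12\mu(R)\geq\tfrac12\mu(r_{j-1}).
\end{equation}

\noindent\textbf{Step 3: the crowded points.} Take a maximal set of crowded points with mutual distances greater than $10R$. The caps of radius $5R$ about them are disjoint, so there are at most $|Y|/m_j$ of them. The caps of radius $11R$ about them contain $B(z,\eta)$ for all crowded $z$. Using a maximal $R$-separated subset and Lemma \ref{lemma:caps}(1), we cover each of these caps by at most $23^n$ caps of radius $R$. By \eqref{eq:size}, the total number of caps is at most
\[
\frac{23^n|Y|}{m_j}\leq\frac{4\big(23C_1\sqrt j\,e^{-j}\big)^n}{\mu(R)}\leq\frac{4e^{-j/2}}{\mu(R)},
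\]
where we choose $j_0$ so that $23C_1\sqrt j\leq e^{j/2}$ for all $j\geq j_0$.

\medskip
\noindent\textbf{Step 4: the remaining points.} Choose $L=\lceil18n/\mu(r_{j-1})\rceil$ points $p$ independently and uniformly. Let $Y'$ be the set of those $z\in Y$ that are not crowded and for which the sets $A_p$ fail to cover $B(z,\eta)$. For $p\in\Omega_z$ we have $B(p,r_j)\cap B(z,\eta)\subseteq A_p$. By Lemma \ref{lemma:wendel} and \eqref{eq:free}, a given $z$ belongs to $Y'$ with probability at most $3^ne^{-3n}\leq e^{-n}$. So there is a choice of points with $|Y'|\leq e^{-n}|Y|$. By Lemma \ref{lemma:caps}(2),
\[
L\leq\frac{19n}{\mu(r_{j-1})}\leq\frac{19n}{\mu(R)}\left(1+\frac{j-1}n\right)^{-cn}\leq\frac{Cne^{-cj}}{\mu(R)}.
\]
The sets $A_p$ and the caps from Step 3 form the required covering.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Let $Y_0$ be a maximal $\eta$-separated subset of $S^n$. The caps $B(z,\eta)$, $z\in Y_0$, cover the sphere, and $|Y_0|\leq1/\mu(\eta/2)\leq(2\sqrt n)^n/\mu(R)$.

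We first choose $\lceil12(j_0+2)n/\mu(R)\rceil$ random caps of radius $R=r_0$. We apply Lemma \ref{lemma:wendel} with $j=0$ and $\Omega=B(z,r_{-1})$, which has measure at least $(1-1/n)^n\mu(R)\geq\mu(R)/4$. It shows that a given cap $B(z,\eta)$ fails to be covered with probability at most $3^ne^{-(j_0+2)n}\leq(2e^{j_0})^{-n}$. Hence, for some choice of the caps, the set $Y$ of those $z\in Y_0$ for which $B(z,\eta)$ is not covered satisfies \eqref{eq:size} with $j=j_0$.

Now we apply Lemma \ref{lemma:step} for $j=j_0,\dots,\lfloor\log n\rfloor$, replacing $Y$ by $Y'$ each time. After round $j$, the condition \eqref{eq:size} holds with $j+1$ in place of $j$. Altogether these rounds use at most
\[
\sum_{j\geq j_0}\frac{Cne^{-cj}}{\mu(R)}\leq\frac{Cn}{\mu(R)}
\]
sets. At the end $|Y|\leq1/\mu(R)$, and we add the caps $B(z,\eta)$, $z\in Y$, to the covering.
\end{proof}

\subsection{The Euclidean case}

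Since Theorem \ref{thm:main} is uniform as $D\to0$, it passes to $\R^n$.

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Fix $n$ and $\delta>0$. A fine triangulation divides $S^n$ into finitely many pieces, each of which is the image of a compact Jordan measurable subset of $\R^n$ under a $(1+\delta)$-bi-Lipschitz map. The area of a cap of radius $R$ is $(1+o(1))\kappa_nR^n$ as $R\to0$. Covering the pieces separately and using \eqref{eq:KT}, we obtain
\[
\limsup_{R\to0}N_n(2R)\,\mu(R)\leq(1+\delta)^{2n}\theta_n.
\]
Conversely, we shrink the pieces to pairwise disjoint compact pieces of the same kind, with total measure at least $1-\delta$. For small $R$, a set of diameter $2R$ meets at most one of them. Hence,
\[
\liminf_{R\to0}N_n(2R)\,\mu(R)\geq(1-\delta)(1+\delta)^{-2n}\theta_n.
\]
So $N_n(2R)\mu(R)\to\theta_n$ as $R\to0$, and the claim follows from Theorem \ref{thm:main} with $D_0=1$.
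\end{proof}

\end{document}
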